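# Freeness minimizes the singular spectrum

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $P$ be a self-adjoint matrix polynomial in elements of finitely many tracial von Neumann algebras. We prove that when the algebras are free, the Lebesgue-singular part of the law of $P$ is dominated by the law of $P$ in every other joint realization of the algebras. Its singular continuous part is unitarily equivalent to a direct sum of operators over the individual algebras. Consequently, a self-adjoint polynomial in free atomless variables has a density unless it is a polynomial in one variable, and tracial matrix-valued freely infinitely divisible distributions have no singular continuous spectrum. We also prove that every nonconstant self-adjoint polynomial in a tuple of finite free Fisher information has a density.

## 1. Introduction

### Background

Belinschi, Popa and Vinnikov [BPV] extended the Bercovici–Pata limit theorems to operator-valued free convolution. The scalar theory has a second part, which describes the measures that free convolution produces. Its operator-valued extension matters because the law of every polynomial in free variables is computed by a matrix-valued free convolution [BMS]. The best previous results that I know of are the following.

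- **Scalar convolutions.** There is no singular continuous part in $\mu^{\boxplus t}$ for $t>1$ [BB], in a nondegenerate sum of free variables [Be], or in a nondegenerate product [Ji, BBH].
- **Atoms.** Nonconstant polynomials in free atomless variables have no atoms [SS]. Atoms of operator-valued convolutions are studied in [BBL]. Arizmendi, Cébron, Speicher and Yin [ACSY] proved that freeness minimizes the atoms of rational functions of normal variables. They describe the corresponding questions about densities as out of reach.
- **Special inputs.** Algebraicity of Cauchy transforms excludes singular continuous spectrum for free variables with algebraic laws [SS, An14], and for virtually free groups (see [Bo]).
- **Free Fisher information.** If it is finite, nonconstant polynomials have no atoms [CS, MSW] and have Hölder distribution functions [BM]. Under the stronger assumption of a dual system, Charlesworth and Shlyakhtenko [CS] showed that the law is not purely singular. They obtained absolute continuity for polynomials homogeneous in each variable.

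This paper treats the singular continuous part for arbitrary polynomials and arbitrary bounded tracial inputs.

### Results

A *tracial algebra* is a von Neumann algebra with a faithful normal tracial state $\tau$. On matrices over it we use the unnormalized trace $\operatorname{Tr}_\tau=\operatorname{Tr}\otimes\tau$, and laws are taken with respect to this trace. We write $M_\infty(A)=B(\ell^2)\bar\otimes A$.

Let $A_1,\dots,A_n$ be tracial algebras and let $\mathcal A$ be their unital algebraic free product. A *coupling* is a tracial algebra $N$ with trace-preserving unital embeddings of all the $A_i$. The tracial free product $M=A_1*\cdots*A_n$ is one coupling. For $P=P^*\in M_k(\mathcal A)$, let $P_N$ be its image in $M_k(N)$ and let $\mu_N$ be the law of $P_N$.

**Theorem A.** *For every coupling $N$,*
$$\mu_M^{\rm sing}\le \mu_N .$$
*Moreover, there are projections $f_i\in M_\infty(A_i)$ of finite trace and self-adjoint $h_i\in f_iM_\infty(A_i)f_i$ such that:*

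1. *the singular continuous part $\mu_M^{\rm sc}$ is the sum of the laws of $h_1,\dots,h_n$;*
2. *in every coupling $N$ there are $u_i\in M_{k\times\infty}(N)$ with*
$$u_i^*u_j=\delta_{ij}f_i,\qquad P_Nu_i=u_ih_i .$$

Thus $\mu_M^{\rm sing}$ is exactly the largest singular measure that is present in all couplings.

**Corollary 1.** *Let $x_1,\dots,x_n$ be free bounded self-adjoint variables with atomless, possibly singular, laws. If a self-adjoint polynomial $P$ with scalar coefficients is not a polynomial in a single variable, then $P(x_1,\dots,x_n)$ has an absolutely continuous law.*

**Corollary 2.** *If free bounded self-adjoint variables have no singular continuous parts, then neither does any self-adjoint matrix polynomial in them. The same conclusion holds for self-adjoint matrices over $\mathbb C[G_1*\cdots*G_n]$ when the $G_i$ are finitely generated and virtually abelian.*

**Corollary 3.** *Let $x$ be any self-adjoint tuple in a tracial algebra and let $t>1$. No self-adjoint matrix polynomial in the free convolution power $x^{\boxplus t}$ has a singular continuous part. In particular, if $X$ has a bounded, tracial, freely infinitely divisible $M_d(\mathbb C)$-valued distribution, then no self-adjoint element of $M_d(\mathbb C)\langle X\rangle$ has a singular continuous part.*

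The last statement covers all bounded tracial matrix-valued distributions in the range of the bijection of [BPV]. It fails without traciality, and it fails for infinite-dimensional base algebras (see §6).

The final theorem does not assume freeness. Recall from [Vo] that $\xi_1,\dots,\xi_n$ are *conjugate variables* for a self-adjoint tuple $x$ if
$$\tau(\xi_jF(x))=(\tau\otimes\tau)(\partial_jF)(x)$$
for all polynomials $F$. Here $\partial_j$ is the derivation with $\partial_jx_i=\delta_{ij}1\otimes1$. Finite free Fisher information means that conjugate variables exist in $L^2$.

**Theorem B.** *For every self-adjoint matrix polynomial $P$ there is a finite set $C_P\subset\mathbb R$ that carries the singular part of the law of $P(x)$ whenever $x$ has conjugate variables in $L^1$. If $x$ has finite free Fisher information and $P$ is scalar and nonconstant, then $P(x)$ has an absolutely continuous law.*

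This applies, for example, to $q$-Gaussian tuples for all $-1<q<1$, by [MS].

### Method

To almost every singular spectral point $E$ we attach a finite-dimensional isotropic subspace of "Cauchy data" of approximate eigenvectors (§3). Von Neumann rank conditions turn out to be Zariski closed, so these subspaces lie on countably many varieties. Sard's theorem then gives separating Hermitian forms for all but countably many $E$ (§4). These forms locate the singular continuous spectrum in the individual algebras and transfer it to any coupling (§5).

Several ingredients have precedents. The self-adjoint linearization is Anderson's [An13]. Finite-rank commutators are used against singular spectrum in [CS], following Kato and Voiculescu. Lemma 5 is a dimension count in the spirit of [Li, BBL]. The atomic inequality for normal variables is due to [ACSY]. Lemma 8 is related to Popa's asymptotic orthogonality [Pop], the state extension argument of [AWW], and Hayes's singular subspaces [Ha].

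## 2. Three tools

**Lemma 1 (linearization).** *There are $d\ge k$ and self-adjoint $X_i\in M_d(A_i)$ such that*
$$L:=\sum_iX_i=\begin{pmatrix}0&C^*\\ C&D\end{pmatrix},\qquad P=-C^*D^{-1}C,$$
*with $D$ invertible over $\mathcal A$. If $P$ is a matrix polynomial in self-adjoint indeterminates, then $L$ can be taken affine in them.*

*Proof.* A monomial $y_1\cdots y_l$ is the upper right entry of $(1-Y)^{-1}$, where $Y$ has $y_1,\dots,y_l$ on its superdiagonal and zeros elsewhere. Taking direct sums gives $P/2=\beta^*(1-Y)^{-1}\gamma$, with $\beta,\gamma$ scalar matrices and $Y$ strictly upper triangular with entries in $\bigcup_iA_i$. Put
$$C=\begin{pmatrix}\beta\\ \gamma\end{pmatrix},\qquad D=-\begin{pmatrix}0&1-Y^*\\ 1-Y&0\end{pmatrix}.\qquad\square$$

Let $\iota:\mathbb C^k\to\mathbb C^d$ be the inclusion of the first block. Put $\pi=\iota\iota^*$ and let $U$ be the block column $(1;-D^{-1}C)$. Then
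$$\iota^*U=1,\qquad (L-E\pi)U=\iota(P-E),\qquad U^*LU=P. \tag{1}$$

**Lemma 2 (Sard).** *Let $Z\subset\mathbb R^l\times\mathbb R$ be semialgebraic. For all but finitely many $E$, every point $(c,E)\in Z$ lies on a $C^1$ arc $s\mapsto(c(s),E+s)$ in $Z$ with $c(0)=c$.*

*Proof.* The set $Z$ is a finite union of smooth semialgebraic manifolds. On each of them the last coordinate has finitely many critical values, by the semialgebraic Sard theorem [BCR, Chapter 9]. At a regular point the required arc exists. $\square$

For a matrix $T$ over a tracial algebra, $\operatorname{rk}T$ is the trace of its range projection. Rank is lower semicontinuous in norm, because
$$\operatorname{rk}T=\sup_{\varepsilon>0}\operatorname{Tr}_\tau\big(T^*T(T^*T+\varepsilon)^{-1}\big).$$

**Lemma 3 (rank).** *Let $c\mapsto T(c)$ be a linear map from $\mathbb C^l$ to the matrices of a fixed shape over a tracial algebra.*

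(a) *Each set $\{c:\operatorname{rk}T(c)\le\rho\}$ is Zariski closed, and $\operatorname{rk}T(c)$ takes only countably many values.*

(b) *If $c(s)$ is a $C^1$ arc with $\operatorname{rk}T(c(s))\le\operatorname{rk}T(c(0))$, then $T(c'(0))$ maps $\ker T(c(0))$ into $\overline{\operatorname{ran}}\,T(c(0))$.*

*Proof.* (a) Let $Z$ be an irreducible component of the Zariski closure of the set. Let $R_j$ be the space of restrictions to $Z$ of polynomials of degree at most $j$, and let $\nu_j=\dim R_j$. Since $\nu_j$ is eventually a polynomial in $j$, we have $\nu_{j+1}/\nu_j\to1$.

Multiplication by $T(\cdot)$, from vectors with coefficients in $R_j$ to vectors with coefficients in $R_{j+1}$, is a matrix $T^{(j)}$ over the algebra. If $\mathrm{ev}_j$ denotes evaluation of $R_j$ at finitely many points $c_a\in Z$, then
$$\mathrm{ev}_{j+1}\,T^{(j)}=\Big(\bigoplus_aT(c_a)\Big)\mathrm{ev}_j .$$
The points of rank at most $\rho$ are Zariski dense in $Z$. We can therefore choose $\nu_{j+1}$ of them so that $\mathrm{ev}_{j+1}$ is bijective. This gives $\operatorname{rk}T^{(j)}\le\rho\,\nu_{j+1}$.

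Now fix $c_0\in Z$ and $\varepsilon>0$. The rank exceeds $\operatorname{rk}T(c_0)-\varepsilon$ on a Euclidean neighbourhood of $c_0$ in $Z$. Such a neighbourhood is Zariski dense in the irreducible complex variety $Z$. Choose $\nu_j$ points in it so that $\mathrm{ev}_j$ is bijective. Then $\operatorname{rk}T^{(j)}\ge(\operatorname{rk}T(c_0)-\varepsilon)\nu_j$. Letting $j\to\infty$ and $\varepsilon\to0$ gives $\operatorname{rk}T(c_0)\le\rho$.

Zariski closed sets satisfy the descending chain condition. So the values of the rank form a well-ordered subset of $\mathbb R$, which is countable.

(b) Let $e$ be the kernel projection of $T(c(0))$. As $s\to0$,
$$T(c(s))(1-e+e/s)\longrightarrow T(c(0))+T(c'(0))e$$
in norm. The limit has rank at most $\operatorname{rk}T(c(0))$. Its range contains the ranges of both $T(c(0))$ and $T(c'(0))e$. Faithfulness of the trace gives the claim. $\square$

## 3. The subspace attached to a singular point

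In §§3–5 we prove Theorem A. Only finitely many elements occur in $P$, so we may assume that each $L^2(A_i)$ is separable. Write $\mu=\mu_M$, and let $p(\cdot)$ be the spectral measure of $P_M$.

Put $m=(n+1)d$ and write $m$-vectors in blocks as $v=(u;w_1;\dots;w_n)$. Define $T_i\in M_{d\times m}(A_i)$ and scalar matrices $\Theta_E$, $\Omega_i$ by
$$T_iv=X_iu-w_i,\qquad \Theta_Ev=\sum_iw_i-E\pi u,\qquad v^*\Omega_i\tilde v=w_i^*\tilde u-u^*\tilde w_i .$$
Let $V=(U;X_1U;\dots;X_nU)$. Then $T_iV=0$ and $\Theta_EV=\iota(P-E)$.

In any unital $*$-representation of $\mathcal A$,
$$T_iv=0\ \text{ for all } i\ \text{ and }\ \Theta_Ev=0\quad\Longrightarrow\quad v=V\xi\ \text{ and }\ P\xi=E\xi,\quad\text{where }\xi=\iota^*u. \tag{2}$$
Indeed, the hypotheses give $Lu=E\pi u$, and the lower block of this equation says $u=U\xi$. The same argument works if $E$ is an operator commuting with $\mathcal A$.

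For an $m$-tuple $v$ of vectors in a Hilbert space, let $\Gamma_v=(\langle v_a,v_b\rangle)_{a,b}$ be its Gram matrix. Thus $\langle Jv,v\rangle=\operatorname{Tr}(J\Gamma_v)$ for scalar matrices $J$. We view an $m\times k$ matrix over $M$ as the $m$-tuple of its rows, which lie in the left module $L^2(M)^{1\times k}$.

For an interval $I$ centred at $E$, put
$$v_I=\mu(I)^{-1/2}\,Vp(I).$$
The matrix measure $(\mathrm{id}\otimes\tau)(Vp(\cdot)V^*)$ has a density $\Gamma(E)$ with respect to $\mu$. By differentiation of measures, for $\mu^{\rm sing}$-almost every $E$,
$$\Gamma_{v_I}\to\Gamma(E)\quad\text{and}\quad |I|/\mu(I)\to0\qquad\text{as }|I|\to0. \tag{3}$$
Call such a point *typical*. Every atom is typical. Let $\Lambda_E=\operatorname{ran}\Gamma(E)$. It is nonzero, because the first $k$ rows of $v_I$ have total squared norm $1$.

Call a nonzero subspace $\Lambda\subset\mathbb C^m$ *$E$-admissible* if $\Theta_E\Lambda=0$ and every form $\Omega_i$ vanishes on $\Lambda\times\Lambda$.

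Recall that $L^2(M)$ is spanned by $\hat1$ and the reduced words, which are the alternating products of trace-zero elements of the $A_i$. Let $o$ be the projection onto $\mathbb C\hat1$.

**Lemma 4.** *If $E$ is typical, then $\Lambda_E$ is $E$-admissible.*

*Proof.* We have $\|\Theta_Ev_I\|_2\le|I|$, so $\Theta_E\Gamma(E)=0$.

Fix $i$. Let $\Pi$ be the projection of $L^2(M)$ onto the closed span of the reduced words whose last letter is in $A_i$. Left multiplication by $A_j$ commutes with $\Pi$ for $j\ne i$, and left multiplication by $A_i$ commutes with $\Pi+o$. Letting $\Pi$ and $o$ act entrywise on columns, we get $[\Pi,L]=X_io-oX_i$.

Expand $[\Pi,U^*LU]$ by the Leibniz rule. The two outer terms vanish, because $LU=\iota P$ and $\iota^*[\Pi,U]=0$. Hence
$$[\Pi,P_M]=U^*(X_io-oX_i)U=V^*(\Omega_i\otimes o)V .$$
Define $B_I:\mathbb C^m\to L^2(M)^k$ by $B_Ic=v_I^*(c\otimes\hat1)$. Then $B_I^*B_I=\Gamma_{v_I}$, and
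$$\|B_I\Omega_iB_I^*\|=\mu(I)^{-1}\big\|p(I)[\Pi,P_M-E]p(I)\big\|\le|I|/\mu(I).$$
Multiply by $B_I^*$ on the left and by $B_I$ on the right. By (3), $\Gamma(E)\Omega_i\Gamma(E)=0$. $\square$

For a subspace $\Lambda\subset\mathbb C^m$ with orthogonal projection $\lambda$, let $e_i(\Lambda)\in M_m(A_i)$ be the projection onto
$$\ker T_i\cap\big(\Lambda\otimes L^2(A_i)\big).$$
This is the kernel projection of $T_i^*T_i+1-\lambda$.

Let $Q_i$ be the projection of $L^2(M)$ onto the closed span of $\hat1$ and the reduced words whose first letter is not in $A_i$. Then
$$\sum_iQ_i=(n-1)1+o. \tag{4}$$
As a left $A_i$-module, $L^2(M)=L^2(A_i)\otimes Q_iL^2(M)$, and $Q_i$ is the projection onto $\hat1\otimes Q_iL^2(M)$. Therefore
$$\|aQ_i\|=\|Q_ia\|=\|a\|_2\quad(a\in A_i),\qquad \operatorname{Tr}(Q_i\,\mathrm{proj}_{\mathcal W}\,Q_i)=\dim_{A_i}\mathcal W \tag{5}$$
for every closed left $A_i$-submodule $\mathcal W$ of $L^2(M)^{1\times k}$.

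**Lemma 5.** *If $E$ is typical and $r=\dim\Lambda_E$, then*
$$\sum_i\operatorname{Tr}_\tau e_i(\Lambda_E)\ \ge\ (n-1)r+\mu(\{E\}).$$

*Proof.* Choose a scalar $r\times m$ matrix $c$ with $c\Gamma(E)c^*=1_r$. The rows of $cv_I$ are asymptotically orthonormal.

Fix $i$ and $\varepsilon>0$. Let $\lambda$ project onto $\Lambda_E$, and put $f=1_{[0,\varepsilon]}(T_i^*T_i+1-\lambda)$. Since $T_iv_I=0$ and $\|(1-\lambda)v_I\|_2\to0$, we have $\|fv_I-v_I\|_2\to0$.

Let $\mathcal W_I$ be the closed $A_i$-module generated by the rows of $fv_I$. It is the closure of the image of $L^2(A_i)^{1\times m}f$ under right multiplication by $v_I$, so its dimension is at most $\operatorname{Tr}_\tau f$. The rows of $cfv_I$ lie in $\mathcal W_I$ and are asymptotically orthonormal. By (5), $\limsup\|Q_icv_I\|_2^2\le\operatorname{Tr}_\tau f$. Let $\varepsilon\to0$, sum over $i$ and use (4):
$$\sum_i\operatorname{Tr}_\tau e_i(\Lambda_E)\ge(n-1)r+\liminf\|o\,cv_I\|_2^2 .$$
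This proves the lemma unless $E$ is an atom.

If $E$ is an atom, put $p_0=p(\{E\})$. The rows of $cv_I$ converge to an orthonormal basis of the linear span $W$ of the rows of $Vp_0$. Let $\delta_1,\dots,\delta_k$ be the standard unit rows. We have $\delta_jp_0\in W\subset L^2(M)^{1\times k}p_0$, so the projection of $\delta_j$ onto $W$ is $\delta_jp_0$. Hence
$$\|o\,cv_I\|_2^2\to\sum_j\|\delta_jp_0\|_2^2=\mu(\{E\}).\qquad\square$$

**The atomic part of Theorem A.** Let $E$ be an atom of $\mu$ and let $N$ be a coupling. The projections $e_i(\Lambda_E)\in M_m(N)$ lie under $\lambda$, which has trace $r$. By Lemma 5 their intersection has trace at least $\mu(\{E\})$. By Lemma 4 and (2), the right $N$-module map $v\mapsto\iota^*u$ is injective on this intersection and takes values in $\ker(P_N-E)$. Thus
$$\mu_N(\{E\})\ge\mu(\{E\}). \tag{6}$$

## 4. Separating forms

**Proposition 6.** *There is a countable set $\mathcal E\subset\mathbb R$ with the following property. If $E\notin\mathcal E$ and $\Lambda$ is $E$-admissible, then there are Hermitian $m\times m$ matrices $J_1,\dots,J_n$ with Gaussian rational entries such that, for $e_i=e_i(\Lambda)$,*
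$$e_iJ_ie_i\le-e_i\quad(1\le i\le n),\qquad \sum_iJ_i\ge n. \tag{7}$$

*Proof.* **Step 1: moving $\Lambda$.** Let $1\le r\le m$, and let each $\rho_i$ be a value of the function $\Phi\mapsto\operatorname{rk}(T_i\Phi)$ on $M_{m\times r}(\mathbb C)$. Consider the set
$$\{(\Phi,E)\in M_{m\times r}(\mathbb C)\times\mathbb R:\ \Theta_E\Phi=0,\ \ \Phi^*\Omega_i\Phi=0,\ \ \operatorname{rk}(T_i\Phi)\le\rho_i\ \text{ for all } i\}.$$
By Lemma 3(a), these are countably many real algebraic sets. Let $\mathcal E$ be the union of their exceptional sets from Lemma 2.

Let $E\notin\mathcal E$. Choose an injective matrix $\Phi=(\Phi_0;\Phi_1;\dots;\Phi_n)$ with range $\Lambda$, and take $\rho_i=\operatorname{rk}(T_i\Phi)$. There is an arc $(\Phi(s),E+s)$ through $(\Phi,E)$ in the corresponding set. With primes denoting derivatives at $0$, put
$$F_i=\Phi_0^*\Phi_i'-\Phi_i^*\Phi_0' .$$
Differentiating $\sum_{i\ge1}\Phi_i(s)=(E+s)\pi\Phi_0(s)$ gives
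$$\sum_iF_i=\Phi_0^*\pi\Phi_0. \tag{8}$$

Suppose $a\in L^2(A_i)^r$ and $T_i\Phi a=0$, that is, $X_i\Phi_0a=\Phi_ia$. By isotropy,
$$(T_i\Phi)^*\Phi_0a=(\Phi_0^*\Phi_i-\Phi_i^*\Phi_0)a=0 .$$
So Lemma 3(b) shows that $T_i\Phi'a$ is orthogonal to $\Phi_0a$. This reads
$$0=\langle(X_i\Phi_0'-\Phi_i')a,\Phi_0a\rangle=-\langle F_ia,a\rangle. \tag{9}$$

**Step 2: there is no common Gram matrix.** Let $\mathcal C_i$ be the closed convex hull of the Gram matrices of unit vectors in $e_iL^2(A_i)^m$. Suppose that some $\Gamma$ lies in every $\mathcal C_i$. Write $\Gamma=\Phi\Gamma_0\Phi^*$. By (9), $\operatorname{Tr}(F_i\Gamma_0)=0$ for all $i$. By (8), $\operatorname{Tr}(\pi\Phi_0\Gamma_0\Phi_0^*)=0$.

Take direct sums and then a Hilbert space ultraproduct. For each $i$ this gives a unital $*$-representation of $A_i$, not necessarily normal, and an $m$-tuple $v^{(i)}$ with Gram matrix $\Gamma$ and $T_iv^{(i)}=0$. After taking multiples, all these Hilbert spaces have the same infinite dimension. The Gram matrices agree, so we can identify the spaces unitarily in such a way that all the $v^{(i)}$ become one tuple $v=(u;w_1;\dots;w_n)$.

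We obtain a representation of $\mathcal A$ in which $T_iv=0$ for all $i$, $\Theta_Ev=0$ and $\pi u=0$. By (2), $v=0$. This contradicts $\operatorname{Tr}\Gamma=1$.

**Step 3: separation.** If $e_j=0$ for some $j$, take $J_j=2n$ and $J_i=-1$ for $i\neq j$. Otherwise, $\mathcal C_1\times\dots\times\mathcal C_n$ is a nonempty compact convex set that misses the linear subspace $\{(\Gamma,\dots,\Gamma)\}$. So there are Hermitian matrices $Y_i$ with
$$\sum_iY_i=0,\qquad \sum_ic_i<0,\qquad\text{where } c_i=\max_{\Gamma\in\mathcal C_i}\operatorname{Tr}(Y_i\Gamma).$$
Put $\gamma=-\sum_ic_i/(n+1)$ and $J_i=Y_i-c_i-\gamma$. Then $e_iJ_ie_i\le-\gamma e_i$ and $\sum_iJ_i=\gamma>0$. Multiply by a large constant and approximate by Gaussian rational matrices. $\square$

## 5. The singular continuous part of Theorem A

### 5.1. Reduction, and the inverse forms

The measure $\mu^{\rm sc}$ is carried by a Lebesgue-null Borel set of typical points that are not atoms and are not in $\mathcal E$. Let $\lambda(E)$ project onto $\Lambda_E$, and write $e_i(E)=e_i(\Lambda_E)$. Both are Borel functions of $E$, the second because it is the strong limit of $(1+l(T_i^*T_i+1-\lambda(E)))^{-1}$ as $l\to\infty$.

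By Lemma 4 and Proposition 6, the carrier splits into countably many Borel sets, on each of which (7) holds with one fixed tuple $(J_i)$. Fix such a set $S$.

**Lemma 7.** *For $E\in S$, the compression of $J_i$ to $\Lambda_E$ has an inverse $G_i(E)$ of norm at most $1$. Extend it by zero to $\mathbb C^m$. There is $\kappa>0$, independent of $E\in S$, such that*
$$T_iG_i(E)T_i^*\ge\kappa\,T_i\lambda(E)T_i^*, \tag{10}$$
$$\sum_i\langle G_i(E)b_i,b_i\rangle\le0\qquad\text{whenever } b_i\in\Lambda_E\text{ and }\sum_ib_i=0. \tag{11}$$

*Proof.* Let $\hat J_i$ be the compression, $r=\dim\Lambda_E$ and $d_i=\operatorname{Tr}_\tau e_i(E)$. By (7), $e_i(E)$ meets the spectral projection $1_{(-1,\infty)}(\hat J_i)$ trivially. So $\hat J_i$ has at least $d_i$ eigenvalues that are $\le-1$.

Also by (7), the form $\hat J=\bigoplus_i\hat J_i$ is $\ge1$ on the diagonal of $\Lambda_E^n$. So it has at least $r$ eigenvalues that are $\ge1$. Lemma 5 gives $r+\sum_id_i\ge nr$. Hence all these counts are exact, and there are no eigenvalues in $(-1,1)$.

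We use the following fact. Let $J$ be an invertible Hermitian scalar matrix, and let $e$ be a projection over a tracial algebra with $eJe\le-e$. If $\operatorname{Tr}_\tau e$ equals the number of negative eigenvalues of $J$, then
$$(1-e)J^{-1}(1-e)\ge(\|J\|+\|J\|^2)^{-1}(1-e).$$
To see this, let $\Sigma$ be the Schur complement of $eJe$. Then $J$ is congruent to $eJe\oplus\Sigma$. Congruence preserves the trace of the negative spectral projection, since that trace is the largest dimension of a closed submodule on which the form is uniformly negative. Hence $\Sigma\ge0$. Finally, $\|\Sigma\|\le\|J\|+\|J\|^2$ and $\Sigma^{-1}=(1-e)J^{-1}(1-e)$.

Apply the fact to $\hat J_i$ and $e_i(E)$. The range of $\lambda(E)T_i^*$ is orthogonal to $e_i(E)$, so (10) follows. Applying it to $-\hat J$ and the diagonal gives (11). $\square$

We regard $\lambda$ and $G_i$ as matrices over $L^\infty(S)=L^\infty(S,\mu)$. By uniform approximation with simple functions, (10) and (11) remain valid on any Hilbert space carrying an action of $\mathcal A$ and a commuting action of $L^\infty(S)$.

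### 5.2. The spectral module is induced from the factors

Let $K=L^2(M)^{1\times k}p(S)$. The algebra $M$ acts on the left, and $\varphi\in L^\infty(S)$ acts by right multiplication by $\varphi(P_M)$. The tuple
$$v=Vp(S)\in K^m$$
satisfies $T_iv=0$. It also satisfies $\lambda v=v$, because $\|(1-\lambda)v\|^2=\int_S\operatorname{Tr}((1-\lambda)\Gamma)\,d\mu=0$. Its components include the rows of $p(S)$, so they generate $K$ as an $M$-module.

Let $\mathfrak A_i$ be the $*$-algebra of simple measurable functions $S\to A_i$. It acts on $K$ and on $\mathcal L_i=L^2(S,\mu;L^2(A_i))$. Let $H_i\subset K$ be the orthogonal complement of the ranges of all bounded $\mathfrak A_i$-linear maps $\mathcal L_i\to K$.

The projection onto $H_i$ commutes with $\mathfrak A_i$ and with its commutant. The module $K\ominus H_i$ embeds in a multiple of $\mathcal L_i$. There is no nonzero intertwiner between $H_i$ and $\mathcal L_i$.

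Let $y\in K^m$ satisfy $\lambda y=y$ and $T_iy=0$ for all $i$, and let $y_i$ be its component in $H_i^m$. The difference $y-y_i$ is still fixed by $\lambda$ and killed by $T_i$. Viewed in a multiple of $\mathcal L_i$, it takes values in the range of $e_i(E)$ almost everywhere. So (7) gives
$$n\|y\|^2\le\sum_i\langle J_iy,y\rangle\le\sum_i\langle J_iy_i,y_i\rangle. \tag{12}$$

Write $\mathbb E_{A_i}$ for the trace-preserving conditional expectation onto $A_i$.

**Lemma 8.** *For $t\in H_i$, $t'\in H_j$ and $x\in M$,*
$$\langle xt,t'\rangle=\delta_{ij}\langle\mathbb E_{A_i}(x)t,t'\rangle .$$

*Proof.* Both sides are normal in $x$, the space $H_i$ is $A_i$-invariant, and $H_j$ is $A_j$-invariant. So it suffices to show that $\langle wt,t'\rangle=0$ in two cases:

- $w$ is a reduced word whose first letter is not in $A_j$ and whose last letter is not in $A_i$;
- $w=1$ and $i\ne j$.

In both cases $(1-Q_j)w(1-Q_i)=0$ on $L^2(M)$. By (5), for contractions $a\in A_i$ and $a'\in A_j$,
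$$\|a'wa\|\le\|w\|\,(\|a\|_2+\|a'\|_2). \tag{13}$$

The projection $1\oplus0$ on $H_i\oplus\mathcal L_i$ belongs to the bicommutant of $\mathfrak A_i$. By Kaplansky's density theorem there are self-adjoint contractions $a_l\in\mathfrak A_i$ with $a_lt\to t$ and $\int_S\|a_l(E)\|_2^2\,d\mu\to0$.

Fix $\varepsilon>0$. The sets $\{E:\|a_l(E)\|_2>\varepsilon\}$ have measure tending to zero, and $L^\infty(S)$ acts normally on $K$. Setting $a_l$ to zero on these sets, we obtain a self-adjoint contraction $a\in\mathfrak A_i$ with $\|at-t\|\le\varepsilon$ and $\|a(E)\|_2\le\varepsilon$ for all $E$. Choose $a'\in\mathfrak A_j$ for $t'$ in the same way.

By (13), the simple function $a'wa$ acts on $K$ with norm at most $2\varepsilon\|w\|$. Hence $\langle wt,t'\rangle=O(\varepsilon)$. $\square$

For a coupling $N$, let $\operatorname{Ind}^NH_i$ be the separated completion of $N\otimes H_i$ for the inner product
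$$\langle a\otimes t,b\otimes t'\rangle=\langle\mathbb E_{A_i}(b^*a)t,t'\rangle .$$
It is a normal $N$-module that contains $H_i$ and is generated by it. Every bounded $A_i$-linear operator on $H_i$ extends to an $N$-linear operator on it. In particular $L^\infty(S)$ acts normally on it.

By Lemma 8, the spaces $\overline{MH_i}\subset K$ are mutually orthogonal and isomorphic to $\operatorname{Ind}^MH_i$. Let $s$ project onto the orthogonal complement of their sum. It commutes with $M$ and $L^\infty(S)$. Applying (12) to $y=sv$ gives $sv=0$, and hence $s=0$. Therefore
$$K=\bigoplus_i\operatorname{Ind}^MH_i. \tag{14}$$

Let $t_i$ be the component of $v$ in $H_i^m$. Then $\lambda t_i=t_i$ and $T_it_i=0$. We claim that
$$\langle J_is\,t_i,t_i\rangle>0\quad\text{for every nonzero positive $\mathfrak A_i$-linear operator $s$ on }H_i. \tag{15}$$
Indeed, extend $s^{1/2}$ to $\operatorname{Ind}^MH_i$, and by zero to the other summands of (14). The extension is nonzero and commutes with $M$ and $L^\infty(S)$. So it sends $v$ to a nonzero tuple $y$ to which (12) applies. Here $y_i=s^{1/2}t_i$, and $y_j=0$ for $j\ne i$. This proves (15).

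### 5.3. Transfer to an arbitrary coupling

Let $N$ be a coupling, and put $K'=\bigoplus_i\operatorname{Ind}^NH_i$. Inside the Hilbert space $\lambda K'^m$ define
$$\mathcal R_i=\overline{\lambda T_i^*K'^d},\qquad \mathcal N=\Big(\sum_i\mathcal R_i\Big)^\perp=\{y\in\lambda K'^m:\ T_iy=0\text{ for all }i\}.$$
By (10),
$$\langle G_ib,b\rangle\ge\kappa\|b\|^2\qquad(b\in\mathcal R_i). \tag{16}$$

The sum $\sum_i\mathcal R_i$ is closed, because the addition map on $\bigoplus_i\mathcal R_i$ is bounded below. To check this, suppose there were unit vectors $(b_i)\in\bigoplus_i\mathcal R_i$ with $\sum_ib_i\to0$. Subtracting the mean from each $b_i$ and applying (11) would give $\limsup\sum_i\langle G_ib_i,b_i\rangle\le0$, which contradicts (16).

Let $\zeta$ be the orthogonal projection of $\sum_i\lambda J_it_i$ onto $\mathcal N$.

**Lemma 9.** *The components of $\zeta$ generate $K'$ under $N$ and $L^\infty(S)$.*

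*Proof.* Let $s$ project onto the orthogonal complement of the submodule that they generate. Acting entrywise, $s$ commutes with $\lambda$, $J_i$, $T_i$ and $T_i^*$, and hence with the projection onto $\mathcal N$. Since $s\zeta=0$, the vector $\sum_i\lambda J_ist_i$ is orthogonal to $\mathcal N$. It therefore equals $\sum_ir_i$ for some $r_i\in\mathcal R_i$.

Put $b_i=\lambda J_ist_i-r_i$, so that $\sum_ib_i=0$. We have $G_i\lambda J_ist_i=st_i$. This vector is orthogonal to $\mathcal R_i$, because $T_i\lambda st_i=0$. By (11),
$$0\ge\sum_i\langle G_ib_i,b_i\rangle=\sum_i\langle J_ist_i,t_i\rangle+\sum_i\langle G_ir_i,r_i\rangle .$$
By (15) and (16), this forces the compression of $s$ to each $H_i$ to vanish. The spaces $H_i$ generate $K'$, so $s=0$. $\square$

Let $\mathbf E$ be the operator on $K'$ given by the function $E\mapsto E$ in $L^\infty(S)$. Since $\Theta_E\lambda(E)=0$, we can apply (2) to $\zeta$. It gives $\zeta=V\xi$, where $\xi\in K'^k$ and
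$$P_N\xi=\mathbf E\xi .$$
The closed $N$-module generated by the components of $\xi$ is invariant under $\mathbf E$, and hence under $L^\infty(S)$. By Lemma 9 it is all of $K'$.

Write $\langle a\xi,\xi\rangle=\operatorname{Tr}_\tau(a\varrho)$ for $a\in M_k(N)$, with $\varrho\ge0$ in $L^1$. The operator $\mathbf E$ is self-adjoint and commutes with $N$, so $\langle aP_N\xi,\xi\rangle=\langle P_Na\xi,\xi\rangle$. Thus $\varrho$ commutes with $P_N$. The map
$$a\xi\longmapsto a\varrho^{1/2}\qquad(a\in M_{1\times k}(N))$$
extends to an $N$-linear isometry $K'\to L^2(N)^{1\times k}$. It carries $\mathbf E$ to right multiplication by $P_N$.

### 5.4. Conclusion

Realize the separable normal $A_i$-module $H_i$ as $L^2(A_i)^{1\times\infty}f_i^S$. The function $E\mapsto E$ acts on it as right multiplication by a self-adjoint $h_i^S\in f_i^SM_\infty(A_i)f_i^S$. Moreover $\operatorname{Ind}^NH_i=L^2(N)^{1\times\infty}f_i^S$.

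Taking $M$-dimensions of spectral subspaces in (14) shows that $\mu|_S$ is the sum of the laws of the $h_i^S$.

On the $i$-th summand of $K'$, the isometry of §5.3 is right multiplication by $(u_i^S)^*$ for some $u_i^S\in M_{k\times\infty}(N)$. These matrices satisfy
$$(u_i^S)^*u_j^S=\delta_{ij}f_i^S,\qquad P_Nu_i^S=u_i^Sh_i^S .$$
The range of $u_i^S$ lies under $1_S(P_N)$, so different sets $S$ give orthogonal ranges. Taking direct sums over the countably many sets $S$ proves statements 1 and 2 of Theorem A.

These statements imply $\mu^{\rm sc}\le\mu_N$. The atomic and singular continuous parts of $\mu$ are mutually singular, so (6) now gives $\mu^{\rm sing}\le\mu_N$. $\blacksquare$

## 6. Proofs of the corollaries

**Proof of Corollary 1.** A nonconstant self-adjoint polynomial in free atomless variables has no atoms [SS]. Suppose that there is a singular continuous part.

Apply Theorem A with $A_i=L^\infty(\nu_i)$, where $\nu_i$ is the law of $x_i$. After relabelling, $f_1\neq0$. View $f_1$ and $h_1$ as measurable $B(\ell^2)$-valued functions. The set $B=\{t:f_1(t)\ne0\}$ has positive $\nu_1$-measure.

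Fix $l$. Consider the coupling by random $l\times l$ matrices
$$Y_i=W_i\operatorname{diag}(t_{i1},\dots,t_{il})W_i^*,$$
where the $W_i$ are Haar unitaries, $t_{ij}$ has law $\nu_i$, and all these variables are independent.

A nonzero polynomial function of $Y_i$ is almost surely nonzero. Indeed, by analyticity in $W_i$, it is a nonzero polynomial in $(t_{ij})_j$ for almost every $W_i$. The zero set of such a polynomial is null for a product of atomless measures. By Fubini's theorem the same holds for polynomial functions of several of the $Y_i$.

With positive probability all the $t_{1j}$ lie in $B$. On this event the partial isometry $u_1$ has rank at least $l$, so it maps onto $\mathbb C^l$. Hence
$$\operatorname{Tr}P(Y)^2=\sum_j\operatorname{Tr}h_1(t_{1j})^2,$$
which depends only on $Y_1$.

So for a set of $Y_1$ of positive probability, the polynomial function $(Y_2,\dots,Y_n)\mapsto\operatorname{Tr}P(Y)^2$ is almost surely constant. It is therefore constant on all Hermitian tuples. Then the entries of the Hermitian matrix $P(Y)$ are bounded polynomials in $(Y_2,\dots,Y_n)$, so they too are constant.

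Thus $P(Y)=P(Y_1,0,\dots,0)$ for all Hermitian $Y_2,\dots,Y_n$ and for a set of $Y_1$ of positive probability. Being a polynomial identity, it holds for all Hermitian $Y_1$. Since $l$ is arbitrary, $P$ involves only the first variable. This is a contradiction. $\square$

**Proof of Corollary 2.** By Theorem A, it suffices to show that the tensor product coupling has no singular continuous part.

The ordered eigenvalues of a Hermitian polynomial matrix are semialgebraic functions. On a semialgebraic manifold, such a function is smooth off a lower-dimensional set and has finitely many critical values. It therefore sends an absolutely continuous measure to an absolutely continuous measure plus finitely many atoms.

In the first case, the product of the marginal laws is a countable sum of absolutely continuous measures on affine subspaces, including points. In the second case, $\prod_iG_i$ has a subgroup $\mathbb Z^l$ of finite index. Its group algebra embeds in matrices over $\mathbb C[\mathbb Z^l]$, preserving normalized traces. We then apply the same observation on the torus $\mathbb T^l$. $\square$

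**Proof of Corollary 3.** Let $A_1=W^*(x)$, and let $A_2=\mathbb C^2$ be generated by a projection $q$ of trace $1/t$. By the Nica–Speicher compression theorem [NS, Lecture 14], the tuple $t\,qxq$ in $qMq$ has the law $x^{\boxplus t}$. Given a self-adjoint matrix polynomial $F$, apply Theorem A to $P=qF(t\,qxq)q$.

The laws of $h_1$ and $h_2$ are atomless. Since $A_2$ is finite-dimensional and $f_2$ has finite trace, $f_2=0$.

Now take the coupling $N=A_1\otimes A_2$. In it $1-q$ is central and $P_N(1-q)=0$. So
$$h_1\otimes(1-q)=u_1^*P_N(1-q)u_1=0 .$$
Thus $h_1=0$, and since its law is atomless, $f_1=0$. This proves the first statement.

An $M_d(\mathbb C)$-valued distribution has the form $\mathrm{id}\otimes\varphi$, where $\varphi$ is the joint law of the $d^2$ self-adjoint coordinates of $X$. We call it tracial if $\varphi$ is a trace. Under this correspondence, operator-valued free convolution is free convolution of tuples.

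An infinitely divisible $\varphi$ has a convolution square root, whose free cumulants are half those of $\varphi$. By the moment–cumulant formula, traciality is equivalent to cyclic invariance of the cumulants, and boundedness is equivalent to an exponential bound on them. So the square root is again bounded and tracial. The first statement applies with $t=2$. $\square$

**Sharpness.** If the base algebra $\mathcal B$ is infinite-dimensional, a constant $X\in\mathcal B$ is infinitely divisible and can have singular continuous spectrum.

Traciality is also needed. Let $\rho$ be any centred, compactly supported probability measure. Its Cauchy transform satisfies $1/G_\rho(z)=z-G_\sigma(z)$ for a finite, compactly supported measure $\sigma$. By the Lévy–Hinčin formula of [PV],
$$\phi(b)=e_{11}\int[(b-t)^{-1}]_{22}\,d\sigma(t),$$
together with its matrix amplifications, is the Voiculescu transform of a freely infinitely divisible $M_2(\mathbb C)$-valued distribution. The equation $b+\phi(b)=z$ is solved by $b=\operatorname{diag}(z-G_\sigma(z),z)$. So the normalized scalar law is $\frac12(\rho+\delta_0)$, and $\rho$ may be singular continuous.

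## 7. Proof of Theorem B

Take an affine linearization $L=a_0+\sum_ja_j\otimes x_j$ from Lemma 1. Let $C_P$ be the finite exceptional set given by Lemma 2 for
$$Z=\{(q,E)\in M_d(\mathbb C)\times\mathbb R:\ q^*a_jq=0\ \ (1\le j\le n),\quad q^*(a_0-E\pi)q=0\}.$$
This set does not depend on $x$.

Let $\mu$ and $p(\cdot)$ be the law and the spectral measure of $P(x)$. Let $\Gamma(E)$ now denote the density of $(\mathrm{id}\otimes\tau)(Up(\cdot)U^*)$ with respect to $\mu$. For $\operatorname{Im}z>0$, the Schur complement formula gives
$$R(z):=(L-z\pi)^{-1}=U(P-z)^{-1}U^*+(0\oplus D^{-1}).$$
Put $G(z)=(\mathrm{id}\otimes\tau)R(z)$ and $g(z)=\int(t-z)^{-1}d\mu(t)$.

Near infinity, $R(z)$ is a power series in $1/z$ with polynomial coefficients. Applying $\partial_j$ coefficientwise to $(L-z\pi)R=1$ gives
$$\partial_jR_{\alpha\beta}=-\sum_{\gamma,\delta}R_{\alpha\gamma}\otimes(a_j)_{\gamma\delta}R_{\delta\beta}.$$
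The conjugate relation and analytic continuation then yield
$$(\mathrm{id}\otimes\tau)(\xi_jR(z))=-G(z)a_jG(z)\qquad(\operatorname{Im}z>0). \tag{17}$$

We use two classical facts, both valid for $\mu^{\rm sing}$-almost every $E$ as $z=E+iy$ and $y\downarrow0$. The first is that $|g(z)|\to\infty$. The second is Poltoratski's theorem [Pol, JL]: for $\varphi\in L^1(\mu)$,
$$\frac1{g(z)}\int\frac{\varphi(t)\,d\mu(t)}{t-z}\longrightarrow\varphi(E).$$
It follows that $G(z)/g(z)\to\Gamma(E)$.

Since $\xi_j\in L^1$, each entry of the left side of (17) is a constant plus the Cauchy transform of a measure absolutely continuous with respect to $\mu$. So the left side is $O(|g(z)|)$. Dividing (17) by $g(z)^2$ gives $\Gamma(E)a_j\Gamma(E)=0$. If $\lambda$ is the range projection of $\Gamma(E)$, this says that
$$\lambda a_j\lambda=0\qquad(1\le j\le n)$$
for $\mu^{\rm sing}$-almost every $E$.

Fix such an $E$ at which the Gram matrices of $u_I=\mu(I)^{-1/2}Up(I)$ also converge to $\Gamma(E)$. Then $u_I$ is bounded in $L^2$, and $\|(1-\lambda)u_I\|_2\to0$. By (1),
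$$\|(L-E\pi)\lambda u_I\|_2\to0,\qquad\|\pi\lambda u_I\|_2\to1. \tag{18}$$
The matrix $\lambda(L-E\pi)\lambda$ equals the scalar matrix $\lambda(a_0-E\pi)\lambda$. By (18) it annihilates $\Gamma(E)$, so it is zero. Hence $(\lambda,E)\in Z$.

Suppose that $E\notin C_P$. Take an arc $(q(s),E+s)$ in $Z$ with $q(0)=\lambda$. Along it, $q(s)^*(L-(E+s)\pi)q(s)=0$. Differentiating at $s=0$ gives
$$q'^*(L-E\pi)\lambda+\lambda(L-E\pi)q'=\lambda\pi\lambda .$$
Evaluate both sides as quadratic forms on $u_I$. By (18), the left side tends to $0$ and the right side tends to $1$. This contradiction shows that $\mu^{\rm sing}$ is carried by $C_P$.

Finally, if $x$ has finite free Fisher information and $P$ is scalar and nonconstant, then $\mu$ has no atoms [CS, MSW]. Since $C_P$ is finite, $\mu^{\rm sing}=0$. $\blacksquare$
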